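# Well-posedness for Plasma–Vacuum Interfaces with Vanishing Density in Ideal Compressible MHD

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional plasma–vacuum interface problem of ideal compressible magnetohydrodynamics (MHD) for a gas whose density tends to zero at the interface while the magnetic field does not. The Alfvén speed is then infinite at the interface. We show that solvability, even for a short time, depends on the arithmetic of the field lines there. For nested flux surfaces with nonzero shear and Diophantine rotation at the edge, we prove local existence and uniqueness of classical solutions. This holds with surface tension, and also without it unless the two magnetic fields agree up to sign on the whole interface. It covers the physical vacuum for every adiabatic exponent $1<\gamma<2$. The Diophantine condition is sharp: near a sheared planar equilibrium with rational or Liouville edge rotation, generic compatible smooth data have no smooth solution on any time interval.

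**Keywords:** ideal compressible MHD, plasma–vacuum interface, physical vacuum, small divisors, well-posedness

**Mathematics Subject Classification (2020):** 76W05, 35R35, 35L80

## 1 Introduction

Let the interface $\Sigma(t)=\{x_1=\varphi(t,x')\}$, $x'\in\mathbb T^2=\mathbb R^2/\mathbb Z^2$, divide $(-1,1)\times\mathbb T^2$ into a plasma region $\Omega^+(t)=\{x_1>\varphi\}$ and a vacuum region $\Omega^-(t)$. The plasma is a polytropic gas with exponent $\gamma>1$ and total pressure $q=p+\frac12|H|^2$:
$$
\begin{aligned}
&\partial_t\rho+\nabla_x\cdot(\rho v)=0,&&\rho(\partial_t+v\cdot\nabla_x)v+\nabla_xq=H\cdot\nabla_xH,\\
&(\partial_t+v\cdot\nabla_x)p+\gamma p\,\nabla_x\cdot v=0,\quad&&\partial_tH=\nabla_x\times(v\times H),\qquad \nabla_x\cdot H=0 .
\end{aligned}\tag{1.1}
$$
The vacuum field satisfies
$$\nabla_x\times h=0,\qquad \nabla_x\cdot h=0\qquad\text{in }\Omega^-(t).\tag{1.2}$$
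With $N=(1,-\nabla_{x'}\varphi)$, the boundary conditions are those of Trakhinin–Wang [17]:
$$
\begin{aligned}
&\partial_t\varphi=v\cdot N,\quad q-\tfrac12|h|^2=\mathfrak s\mathcal H(\varphi),\quad H\cdot N=h\cdot N=0\quad\text{on }\Sigma(t),\\
&v_1=H_1=0\ \text{ on }\{x_1=1\},\qquad h\times\mathbf e_1=\boldsymbol j_{\rm c}\ \text{ on }\{x_1=-1\}.
\end{aligned}\tag{1.3}
$$
Here $\mathcal H(\varphi)=\nabla_{x'}\cdot(\nabla_{x'}\varphi/|N|)$, the constant $\mathfrak s\ge0$ is the surface tension, and $\boldsymbol j_{\rm c}(t,x')$ is a smooth, tangential, divergence-free current.

Secchi–Trakhinin [14] proved local well-posedness for $\mathfrak s=0$ when $H\times h\neq0$ on the interface. Trakhinin–Wang treated $h=0$ under a Taylor sign condition [16], and general $h$ for $\mathfrak s>0$ [17]. These theorems assume that the density is bounded away from zero, so that (1.1) is uniformly hyperbolic up to the interface. They do not apply to a gas that thins out continuously into the vacuum.

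For the Euler equations, this is the physical vacuum problem, in which $\rho^{\gamma-1}$ is comparable to the distance to the boundary. It was solved by Coutand–Shkoller [3] and Jang–Masmoudi [10]; see also Ifrim–Tataru [9]. Hao [8] recently obtained a three-dimensional MHD counterpart with $h=0$ and with $H$ decaying so fast that the Alfvén speed tends to zero at the boundary. In magnetic confinement, however, the field does not vanish at the edge, and the Alfvén speed $|H|/\sqrt\rho$ tends to infinity. To our knowledge, no existence theorem has been available for the three-dimensional problem in this regime.

The main new difficulty comes from the absence of inertia on $\Sigma(t)$. The field there must be force-free at every instant. When the interface deforms, its field lines must therefore slip sideways by an amount $\chi$ that solves an equation of the type $(H\cdot\nabla_x)^2\chi=g$ on a torus. Such magnetic differential equations and their small divisors are familiar in the theory of equilibria (Kruskal–Kulsrud [11], Grad [5], Bruno–Laurence [2]). We show that they also govern the local Cauchy problem. Theorem 2.1 gives existence and uniqueness when the edge rotation is Diophantine, with no smallness assumption and no sign condition on the acceleration. Theorem 2.2 shows that, near sheared planar equilibria, this condition is necessary as well as sufficient for smooth solvability.

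The proof uses the action principle of Newcomb [13], with a Lagrangian vertical coordinate and Eulerian horizontal coordinates as in [8]. We put the second variation into a time-dependent version of the form of Bernstein et al. [1]. The kinetic energy does not control the displacement near the interface, so terms that are usually of lower order must be absorbed in another way. Irrationality makes the parallel current constant on the interface. As in Woltjer's principle [18], the current then enters through a helicity-type form, which we show to be negligible. Magnetic shear gives a Hardy inequality of the kind underlying Suydam's criterion [15]. The Diophantine condition controls the sideways displacement with a fixed loss of derivatives. We conclude by Moser's iteration [12] with an approximate inverse in the sense of Zehnder [19], smoothing only in time and along flux surfaces. The obstruction in Theorem 2.2 is related to the resonant current sheets of Hahm–Kulsrud [6], which take infinite time to form when the density is positive.

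We do not treat the physical vacuum with $\gamma\ge2$, fields without flux surfaces near the edge, or the case $\mathfrak s=0$, $H\equiv\pm h$ on the interface.

Section 2 states the results. Section 3 solves the linearized problem, Section 4 proves Theorem 2.1, and Section 5 proves Theorem 2.2.

## 2 Main Results

### 2.1 Nonlinear problem

We label the flux surfaces by $r\in I=[0,\ell]$, with $r=0$ at the interface. From now on $\nabla$, div and curl act on $x'$ at fixed $(t,r)$, and a subscript $r$ denotes a derivative at fixed $(t,x')$. For $b=(b_2,b_3)$ we put $b^\perp=(-b_3,b_2)$ and $\operatorname{curl}b=\partial_2b_3-\partial_3b_2$.

Let $\mathcal C^i$ be the space of functions on $[0,T]\times I\times\mathbb T^2$ whose derivatives of order at most $i$ in $r$, and of any order in the other variables, are continuous. We use the same symbol for time-independent functions. Fix
$$
\alpha>1,\qquad \omega(r)=(\cos\iota(r),\sin\iota(r)),\qquad \rho_0=r^\alpha\tilde\rho(r,\theta),\qquad p_0=r^{\alpha+1}\tilde p(r,\theta),\tag{2.1}
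$$
where $\iota\in C^1(I)$ and $\tilde\rho,\tilde p\in\mathcal C^1$ are positive. The squared sound speed will be comparable to $r$. The physical vacuum with bounded entropy is the case $\alpha=1/(\gamma-1)$; for instance, $\gamma=5/3$ gives $\alpha=3/2$.

A *state* is a pair $X=(Z,\Theta)$ with $Z\in\mathcal C^2$, $\Theta-x'\in\mathcal C^1$ and
$$J:=Z_r>0,\qquad \Delta:=\det\nabla\Theta>0,\qquad \varphi:=Z|_{r=0}>-1,\qquad Z|_{r=\ell}=1 .$$
The flux surfaces are the graphs $x_1=Z(t,r,x')$. On each of them, $\theta=\Theta(t,r,x')\in\mathbb T^2$ are the usual magnetic coordinates, in which the field lines are straight with direction $\omega(r)$. The normalization $|\omega|=1$ fixes the label $r$.

Write $\Gamma b=(b\cdot\nabla Z,b)$ for $b\in\mathbb R^2$, and $V^\flat=\Gamma^{\mathsf T}V=V'+V_1\nabla Z$ for $V=(V_1,V')\in\mathbb R^3$. Set
$$
\begin{gathered}
w=-(\nabla\Theta)^{-1}\Theta_t,\qquad D_t=\partial_t+w\cdot\nabla,\qquad B=\Delta(\nabla\Theta)^{-1}\omega=-\nabla^\perp(\omega^\perp\cdot\Theta),\\
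m=\rho_0(r,\Theta)\Delta,\qquad n=p_0(r,\Theta)^{1/\gamma}\Delta .
\end{gathered}
$$
The physical variables at the point $(Z,x')$ are
$$\rho=m/J,\qquad p=(n/J)^\gamma,\qquad v=(D_tZ,w),\qquad H=\Gamma B/J.\tag{2.2}$$
They are $C^1$ up to the boundary, and $H$ vanishes nowhere.

The particle map $\mathsf x:(t,r,\theta)\mapsto(Z,x')$ has velocity $v$ and Jacobian $\mathsf J=J/\Delta$. Formulas (2.2) read $\rho=\rho_0/\mathsf J$, $p=p_0\mathsf J^{-\gamma}$ and $H=\omega\cdot\nabla_\theta\mathsf x/\mathsf J$. Hence all equations in (1.1) other than the momentum equation hold, as do the boundary conditions on $v$ and $H$.

The vacuum field is $h=\nabla_x\Phi$. The potential $\Phi$ is harmonic, is the sum of a linear and a periodic function of $x'$, is prescribed on $\{x_1=-1\}$, and has zero normal derivative on $\Sigma(t)$. Thus $h$ is determined by $\varphi$ and $\boldsymbol j_{\rm c}$.

Put $a=D_tv$ and
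$$F=(\nabla\Theta)^{-\mathsf T}(ma^\flat+J\nabla p)\in r^\alpha\mathcal C^1 .$$
We take the vertical and $\flat$ components of the momentum equation and use
$$\tfrac J2\nabla|H|^2-(B\cdot\nabla H)^\flat=-(\operatorname{curl}H^\flat)B^\perp .$$
Problem (1.1)–(1.3) becomes
$$
\begin{aligned}
E_Z&:=ma_1+q_r-B\cdot\nabla H_1=0,\\
E_\Theta&:=(\operatorname{curl}H^\flat)\,\omega^\perp-F=0,\\
E_\Sigma&:=q|_{r=0}-\tfrac12|h|^2\big|_{\Sigma(t)}-\mathfrak s\mathcal H(\varphi)=0,\qquad (X,X_t)|_{t=0}=(X_0,X_1).
\end{aligned}\tag{2.3}
$$

### 2.2 Main results

For $r>0$, the first two equations in (2.3) can be solved for $X_{tt}$. They therefore determine $X_i=\partial_t^iX|_{t=0}$ recursively.

**Definition 2.1.** The data are *compatible* if $X_0$ is a state, $X_i\in\mathcal C^2\times\mathcal C^1$ for all $i\ge1$, and the formal series $\sum X_it^i/i!$ satisfies $E_\Sigma=0$ and $Z|_{r=\ell}=1$.

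Compatibility is necessary for a state to solve (2.3). Our other hypotheses are
$$|\omega(0)\cdot k|\ge c_0|k|^{-\tau}\quad\text{for some }c_0,\tau>0\text{ and all }k\in2\pi\mathbb Z^2\setminus\{0\},\tag{2.4}$$
$$\iota'(0)\ne0,\tag{2.5}$$
$$\mathfrak s>0,\quad\text{or}\quad H\not\equiv h\ \text{ and }\ H\not\equiv-h\ \text{ on }\Sigma(0).\tag{2.6}$$
If $\alpha$ is rational with denominator $L$, we call a function *smooth* if it is $C^\infty$ in $(t,y,x')$ up to the boundary, where $y=r^{1/L}$. For integer $\alpha$ this is ordinary smoothness.

**Theorem 2.1.** *Assume (2.1) and (2.4)–(2.6), and let the data be compatible. Then, for some $T>0$, exactly one state on $[0,T]$ solves (2.3). If $\alpha$ is rational and $\iota,\tilde\rho,\tilde p,X_0,X_1$ are smooth, then the solution is smooth.*

**Remark 2.1.** The proof is unchanged if $Z|_{r=\ell}$ is any prescribed $C^\infty$ function. Flux surfaces are therefore needed only in a collar of the interface. Indeed, suppose a $C^\infty$ local solution is given away from the interface, where (1.1) is uniformly hyperbolic. We let it prescribe the motion of the surface $r=\ell$. The two solutions then agree near that surface for a short time, by the local $L^2$ estimate for their difference, whose boundary term vanishes.

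For the converse, let $\iota,\tilde\rho,\tilde p\in C^\infty(I)$ be independent of $\theta$. Given $\bar q>0$, define a *planar equilibrium* $\bar X=(\bar Z,x')$ by
$$p_0\bar J^{-\gamma}+\tfrac12\bar J^{-2}=\bar q,\qquad \bar Z(r)=1-\int_r^\ell\bar J,$$
assuming that $\bar\varphi=\bar Z(0)>-1$. The vacuum field $\bar h$ is a constant horizontal vector with $|\bar h|^2=2\bar q$, and $\boldsymbol j_{\rm c}=\bar h\times\mathbf e_1$. Let $\mathscr F$ be the Fréchet space of functions in $C^\infty(I\times\mathbb T^2)$ that vanish to infinite order at $r=0$ and $r=\ell$.

**Theorem 2.2.** *Let $\alpha>1$ be rational, and let $\bar X$ be a planar equilibrium satisfying (2.5) and (2.6). For every $f\in\mathscr F$, the data $X_0=\bar X$, $X_1=(f,0)$ are smooth and compatible. Moreover:*

1. *If (2.4) holds, then (2.3) has a local smooth solution for every $f\in\mathscr F$.*
2. *If (2.4) fails, then for all $f$ in a dense $G_\delta$ subset of $\mathscr F$, problem (2.3) has no smooth solution on any interval $[0,T]$, $T>0$.*

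### 2.3 Notation

(a) The norm $|f|_{i,s}$ is the supremum of the derivatives of order at most $i$ in $r$ and at most $s$ in $(t,x')$. We call the latter derivatives *tangential*. A *variation* is a pair $Y=(\zeta,\vartheta)\in\mathcal C^2\times\mathcal C^1$ with $\zeta|_{r=\ell}=0$. A *source* is a triple $f=(f_Z,f_\Theta,f_\Sigma)\in\mathcal C^0\times\mathcal C^1\times C^\infty$. We set
$$|Y|_s=|\zeta|_{2,s}+|\vartheta|_{1,s},\qquad |f|_s=|f_Z|_{0,s}+|f_\Theta|_{1,s}+\|f_\Sigma\|_{C^s}.$$
The letter $d$ denotes a large integer independent of $s$, which may increase finitely many times. An unmarked norm $\|\cdot\|$ is an $L^2$ norm.

(b) A function *vanishes in the past* if it vanishes to infinite order at $t=0$. We extend it by zero to $t<0$. Choose a Schwartz kernel in $(t,x')$, supported in $t\ge0$, with integral one and all higher moments zero; such kernels exist by [4]. Convolution at scale $R^{-1}$ defines operators $S_R$ that preserve variations and sources vanishing in the past. For $s\le s'$ and $R\ge1$,
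$$|S_Rf|_{s'}\le CR^{s'-s}|f|_s,\qquad |f-S_Rf|_s\le CR^{s-s'}|f|_{s'} .$$
These bounds, and the interpolation inequalities that follow from them, are uniform in $T$.

(c) We also use $(t,r,\theta)$ as coordinates. In them we write $\partial_r$ for the derivative at fixed $\theta$, and
$$\partial_\parallel=\omega\cdot\nabla_\theta,\qquad\partial_\perp=\omega^\perp\cdot\nabla_\theta,\qquad k_\parallel=\omega\cdot k,\qquad k_\perp=\omega^\perp\cdot k .$$
Then $D_t$ becomes $\partial_t$, $B\cdot\nabla=\Delta\partial_\parallel$, $f_r=\partial_rf+\Theta_r\cdot\nabla_\theta f$ and $d\theta=\Delta\,dx'$.

(d) We use the standard tame estimates for products, compositions, inverses of diffeomorphisms and solutions of elliptic boundary problems [7, Part II].

## 3 Linear Well-posedness

### 3.1 Main theorem for the linearized problem

The component $\omega\cdot E_\Theta$ and the mean of $\omega^\perp\cdot E_\Theta$ carry a factor $r^\alpha$, which we divide out. Define
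$$\Pi f=(\omega\cdot f)\omega+\Big(\int_{\mathbb T^2}\omega^\perp\cdot f\,dx'\Big)\omega^\perp,\qquad \Lambda=r^\alpha\Pi+(1-\Pi),$$
and $\mathbb P(X)=(E_Z,\Lambda^{-1}E_\Theta,E_\Sigma)$. A curl has zero mean, so
$$\Lambda^{-1}E_\Theta=(\operatorname{curl}H^\flat)\omega^\perp-\big(\Pi+r^\alpha(1-\Pi)\big)r^{-\alpha}F.\tag{3.1}$$
Thus $\mathbb P(X)$ is a source for every state $X$.

For a variation $Y=(\zeta,\vartheta)$, let $\delta$ denote differentiation along $X+\varepsilon Y$ at $\varepsilon=0$, and write
$$\vartheta=\sigma\omega+\chi\omega^\perp,\qquad u=-(\nabla\Theta)^{-1}\vartheta .$$
Let $\mathcal D$ be the symmetric differential operator on $\vartheta$ whose quadratic form is $2\int(\omega\cdot E_\Theta)\,u\cdot\nabla\sigma\,dx'$. The effective linearized operator is
$$\mathbb L(X)Y=\mathbb P'(X)Y-(0,\Lambda^{-1}\mathcal D\vartheta,0).$$

Throughout this section $X^a$ is a fixed state for which $\mathbb P(X^a)$ vanishes in the past and (2.4)–(2.6) hold. We linearize at $X=X^a+W$, where the variation $W$ vanishes in the past and $|W|_d\le1$. For small $T$ this is a state. Since $\omega\cdot E_\Theta=r^\alpha\omega\cdot\Lambda^{-1}E_\Theta$,
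$$|\mathbb P'(X)Y-\mathbb L(X)Y|_0\le C|\mathbb P(X)|_1|Y|_1.\tag{3.2}$$

**Theorem 3.1.** *There are $d$ and $T_0>0$ with the following property. For $T\le T_0$, $W$ as above, and any source $f$ vanishing in the past, exactly one variation $Y$ vanishing in the past solves $\mathbb L(X)Y=f$. For all $s\ge0$,*
$$|Y|_s\le C_s\big(|f|_{s+d}+|W|_{s+d}|f|_d\big),\tag{3.3}$$
*with $C_s$ independent of $T$, $W$ and $f$.*

A quantity is *tamely bounded* in a given norm if its tangential derivatives of order at most $s$ are bounded in that norm by the right side of (3.3). The symbol $\mathrm c$ denotes any scalar or matrix coefficient with $|\mathrm c|_{0,s}\le C_s(1+|W|_{s+d})$.

### 3.2 Reformulation

We replace $Y$ by $U=(z,\psi,\eta)$, regarded as a function of $(t,r,\theta)$, where
$$z=\zeta/J,\qquad z\Theta_r-\vartheta=\eta\omega+\psi\omega^\perp .$$
In particular $\chi=\kappa z-\psi$ with $\kappa=\omega^\perp\cdot\Theta_r$. Set
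$$P=(P_1,P_2,P_3)=\big(\partial_\parallel z,\ \partial_\parallel\psi-\iota'z,\ \partial_rz+\partial_\perp\psi\big).$$
The map $U\mapsto P$ commutes with derivatives in $(t,\theta)$. We also define
$$Q=\delta H-zH_r,\qquad \mathbf q=\delta B-(zB)_r,\qquad K=(H^\flat)_r-\nabla(JH_1)=(H_r)^\flat-J\nabla H_1 .$$
Let $\Phi_\zeta$ be the periodic harmonic function in $\Omega^-(t)$ that vanishes on $\{x_1=-1\}$ and satisfies $N\cdot\nabla_x\Phi_\zeta=\operatorname{div}(\zeta h')$ on $\Sigma(t)$. Sources and variations are paired by
$$\langle f,Y\rangle=\int(f_Z\zeta+\Lambda f_\Theta\cdot\vartheta)\,dx'dr\,dt+\int f_\Sigma\,\zeta|_{r=0}\,dx'dt .$$

**Lemma 3.1.** *The operator $\mathbb L(X)$ is symmetric on variations compactly supported in time, and*
$$\langle\mathbb L(X)Y,Y\rangle=\int\Big(-\int\rho_0|\partial_t(\mathsf MU)|^2d\theta\,dr+\mathcal W(t;U)\Big)dt,\qquad \mathcal W=\mathcal W_++\mathcal W_K+\mathcal R .$$
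*Here $\mathsf M$ and $\mathsf M^{-1}$ are coefficients of type $\mathrm c$, and*
$$
\begin{aligned}
\mathcal W_+&=\int\big(J|Q|^2+\gamma pJ(P_3+\partial_\parallel\eta+\mathrm cU)^2\big)dx'dr+\int_{\Omega^-(t)}|\nabla_x\Phi_\zeta|^2+\mathfrak s\int_{r=0}\mathsf B\nabla\zeta\cdot\nabla\zeta\,dx',\\
\mathcal W_K&=\int\big(2zK\cdot\mathbf q+Jz^2K\cdot H'_r\big)dx'dr,\\
\mathcal R&=\int\big(r^\alpha U\cdot(\mathrm cU+\mathrm cP)+r^{\alpha-1}\mathrm cz^2\big)d\theta\,dr+\int_{r=0}\mathrm cz^2d\theta .
\end{aligned}
$$
*The matrix $\mathsf B$ is positive definite, $\mathbf q=\mathrm cP$, and $Q=\mathrm cP$ with a uniformly invertible matrix.*

*Proof.* The triple $(E_Z,E_\Theta,q|_{r=0})$ is the gradient of
$$\int\Big(-\frac m2|v|^2+\mathfrak e(n,J)+\frac{|\Gamma B|^2}{2J}\Big)dx'dr\,dt,\qquad \mathfrak e=\frac{n^\gamma J^{1-\gamma}}{\gamma-1}.\tag{3.4}$$
We compute the second variation of (3.4), and then the remaining boundary terms.

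**Step 1: the magnetic energy.** Both $J$ and $B$ are linear in $X$, and $\delta B=-\nabla^\perp\chi$. The second variation is therefore
$$\int\big(J|\delta H|^2+2H_1\,\delta B\cdot\nabla\zeta\big)dx'dr .\tag{3.5}$$
From $H=\Gamma H'$ we get
$$\delta H=(H'\cdot\nabla\zeta)\mathbf e_1+\Gamma\delta H',\qquad H_r=(H'\cdot\nabla J)\mathbf e_1+\Gamma H'_r,$$
so $Q=(B\cdot\nabla z)\mathbf e_1+\Gamma\mathbf q/J$. The field $(B\cdot\nabla z,\mathbf q)$ is the curl, in the coordinates $(r,x')$, of the one-form
$$\chi\,dr+zB^\perp\cdot dx'=-\psi\,dr+z\omega^\perp\cdot d\theta .$$
In the coordinates $(r,\theta)$, the curl of this form is $(P_1,P_2\omega^\perp-P_3\omega)$. This proves the assertions about $Q$ and $\mathbf q$.

In (3.5), insert $\delta H=Q+zH_r$, integrate the second term by parts, and write $\delta B=\mathbf q+(zB)_r$. The integrand becomes
$$J|Q|^2+2zK\cdot\mathbf q+J(H_1)_rB\cdot\nabla(z^2)-J(B\cdot\nabla H_1)(z^2)_r+z^2\big(J|H_r|^2-2JB_r\cdot\nabla H_1\big).$$
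Integrating the third and fourth terms by parts gives a boundary term $\mathrm cz^2$. The coefficient of $z^2$ in the interior is then
$$-(B\cdot\nabla J)(H_1)_r+(J_rB-JB_r)\cdot\nabla H_1+J|H_r|^2=JK\cdot H_r' .$$
Here we used $J_rB-JB_r=-J^2H_r'$ and $|H_r|^2=(H'\cdot\nabla J)(H_1)_r+H'_r\cdot(H_r)^\flat$.

**Step 2: the kinetic and internal energies.** At fixed $\theta$, the first and second variations of $\Theta^{-1}$ are $u$ and $u_2$, where
$$\nabla\Theta\,u_2=-2u\cdot\nabla\vartheta-\nabla^2\Theta(u,u).$$
Consequently
$$\delta\mathsf x=\zeta\mathbf e_1+\Gamma u=:\mathsf MU,\qquad \delta^2\mathsf x=\big(2u\cdot\nabla\zeta+\nabla^2Z(u,u)\big)\mathbf e_1+\Gamma u_2 .$$
The kinetic term contributes $\int(-m|D_t\delta\mathsf x|^2+ma\cdot\delta^2\mathsf x)$.

The measure $n\,dx'$ is the image of a fixed measure under $\Theta^{-1}$, and $n\nabla\mathfrak e_n=J\nabla p$. Hence the internal energy contributes
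$$\int\Big(\gamma pJ\Big(\frac{\zeta_r}J+\frac{\operatorname{div}(nu)}n\Big)^2+J\nabla p\cdot u_2+n\nabla^2\mathfrak e_n(u,u)\Big).\tag{3.6}$$
The squared quantity equals $P_3+\partial_\parallel\eta+\mathrm cU$.

Apart from the two squares and terms $r^\alpha\vartheta\cdot\mathrm c\vartheta$, we are left with
$$-2(F\cdot\omega)\,u\cdot\nabla\sigma-2(F\cdot\omega^\perp)\,u\cdot\nabla\chi+2ma_1\,u\cdot\nabla\zeta .\tag{3.7}$$
The first term is the one removed in the definition of $\mathbb L$. Since $u\cdot\nabla=-\sigma\partial_\parallel-\chi\partial_\perp$, the others are combinations of
$$\sigma\partial_\parallel\chi,\qquad\sigma\partial_\parallel\zeta,\qquad\chi\partial_\perp\chi,\qquad\chi\partial_\perp\zeta$$
with coefficients in $r^\alpha\mathcal C^1$.

The first two products have the form allowed in $\mathcal R$. So does the third, after an integration by parts. In the fourth, integration by parts leaves $z\partial_\perp\chi$, and
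$$\partial_\perp\chi=\partial_\perp(\kappa z)-P_3+\partial_rz .$$
The products $z\partial_\perp z$ and $z\partial_rz$ are derivatives of $z^2/2$. The coefficient of the latter lies in $r^\alpha\mathcal C^1$, so it gives the term $r^{\alpha-1}\mathrm cz^2$.

**Step 3: the boundary.** The variation of $-\frac12|h|^2|_{\Sigma(t)}$ is $-h'\cdot\nabla(\Phi_\zeta|_{\Sigma(t)})+\mathrm c\zeta$. By Green's formula, the first term paired with $\tilde\zeta$ gives $\int\nabla_x\Phi_\zeta\cdot\nabla_x\Phi_{\tilde\zeta}$. Finally, $\delta\mathcal H=\operatorname{div}(\mathsf B\nabla\zeta)$ with $\mathsf B=|N|^{-1}I_2-|N|^{-3}\nabla\varphi\otimes\nabla\varphi$. ∎

### 3.3 Coercivity

Put $\nu=\max\{\tau,(\tau+1)\alpha/2\}$. Then
$$|k_\parallel(r)|+r^{\alpha/2}\gtrsim|k|^{-\nu}\qquad(r\in I,\ k\ne0).\tag{3.8}$$
Indeed, by (2.4) the first term is at least $\frac12c_0|k|^{-\tau}$ when $r$ is below a small multiple of $|k|^{-\tau-1}$. For larger $r$ the second term suffices.

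Let $\mathbb H=L^2(r^\alpha dr\,d\theta)^3$. Take $e=1$ if $\mathfrak s>0$ and $e=\frac12$ if $\mathfrak s=0$. Let $\mathbb V$ be the Hilbert space of all $U$ with $z(\ell)=0$ and finite norm
$$\|U\|_{\mathbb V}^2=\|U\|_{\mathbb H}^2+\|z\|^2+\|P\|^2+\|r^{(\alpha+1)/2}\partial_\parallel\eta\|^2+\|z(0)\|_{H^e}^2 .$$
The traces are defined through the Fourier coefficients in $\theta$. By (3.8), the first three terms control $\psi_k$ in $L^2(I)$ for $k\ne0$, and hence every $z_k$ in $H^1(I)$. In particular,
$$\|\psi_k\|\lesssim|k|^\nu\|U_k\|_{\mathbb V}\quad(k\neq0),\qquad \|\partial_rz_k\|\lesssim(1+|k|)^{\nu+1}\|U_k\|_{\mathbb V}.\tag{3.9}$$
The form $\mathcal W$ is bounded on $\mathbb V$. We call a quantity *negligible* if, for every $\varepsilon>0$, its modulus is at most $\varepsilon\|U\|_{\mathbb V}^2+C_\varepsilon\|U\|_{\mathbb H}^2$.

**Lemma 3.2.** *The following are negligible:*

1. *$\int|g||z|(|z|+|P|)\,d\theta\,dr$, where $g$ is continuous and $g|_{r=0}=0$;*
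2. *$\|z(0)\|^2$;*
3. *$\mathcal I(U):=\int(2z\partial_\parallel\psi-\iota'z^2)\,d\theta\,dr$.*

*Proof.* For (1), split the integral at a small value of $r$.

For fixed $k$, the quantity $\|z_k\|_{L^\infty(I)}^2$ is negligible by (3.9) and the compactness of $H^1(I)\subset C(I)$. Since $e>0$, the high frequencies of $z(0)$ contribute arbitrarily little, and (2) follows. The same observation deals with any finite set of frequencies in (3).

For large $k$, we use $k_\parallel'=\iota'k_\perp$, $k_\perp'=-\iota'k_\parallel$ and $\partial_rz_k=P_{3,k}-ik_\perp\psi_k$. They give
$$
\begin{aligned}
|k|^2\big(2\operatorname{Re}(\bar z_k\,ik_\parallel\psi_k)-\iota'|z_k|^2\big)
={}&-\partial_r\big(k_\parallel k_\perp|z_k|^2\big)-2\iota'|k_\parallel z_k|^2\\
&+2\operatorname{Re}\Big(k_\parallel\bar z_k\big(k_\perp P_{3,k}+k_\parallel\cdot ik_\parallel\psi_k\big)\Big).
\end{aligned}
$$
Thus the frequency $k$ contributes at most $|z_k(0)|^2+C|k|^{-1}\|U_k\|_{\mathbb V}^2$ to $|\mathcal I|$. This proves (3). ∎

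**Proposition 3.3.** *If $T_0$ is small, there are $c_1,C>0$ such that*
$$\mathcal W(t;U)\ge c_1\|U\|_{\mathbb V}^2-C\|U\|_{\mathbb H}^2\qquad(0\le t\le T\le T_0).$$

*Proof.* The form $\mathcal W(0;\cdot)$ does not depend on $W$, and $\partial_t\mathcal W$ is uniformly bounded on $\mathbb V$ (see §3.4). It therefore suffices to take $t=0$, where equations (2.3) hold.

**Step 1: the edge current.** We have
$$B\cdot K=J\big(\tfrac12(|H|^2)_r-B\cdot\nabla H_1\big)=-J(ma_1+p_r).$$
Hence $K=\mu B^\perp$ at $r=0$ for some function $\mu$. Moreover,
$$\operatorname{curl}K=(\operatorname{curl}H^\flat)_r=(F\cdot\omega^\perp)_r,$$
which vanishes at $r=0$ because $\alpha>1$. Thus $B\cdot\nabla\mu=0$. Since $\omega(0)$ is irrational, $\mu$ is constant.

By Lemma 3.2(1), replacing $K$ by $\mu B^\perp$ changes $\mathcal W_K$ by a negligible amount. Now
$$B^\perp\cdot\delta B=-\Delta\partial_\parallel\chi,\qquad JB^\perp\cdot H'_r=B^\perp\cdot B_r=\Delta(\iota'-\partial_\parallel\kappa).$$
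The form obtained by this replacement is therefore
$$\mu\int\big(-2z\partial_\parallel\chi+(\partial_\parallel\kappa-\iota')z^2\big)d\theta\,dr=\mu\,\mathcal I(U).$$
Lemma 3.2 shows that $\mathcal W-\mathcal W_+$ is negligible.

**Step 2: interior terms.** By the form of $\mathcal W_+$,
$$\|P\|^2+\|r^{(\alpha+1)/2}\partial_\parallel\eta\|^2\lesssim\mathcal W_++\|U\|_{\mathbb H}^2 .$$
We also have the identity
$$\iota'(0)\|z\|^2=\mathcal I(U)-2\int zP_2+\int(\iota'(0)-\iota')z^2 .$$
By (2.5), $\|z\|^2$ is bounded by $C\mathcal W_+$ plus a negligible quantity.

**Step 3: the trace.** If $\mathfrak s>0$, then $\|z(0)\|_{H^1}^2\lesssim\mathcal W_++\|z(0)\|^2$.

Let $\mathfrak s=0$. On $\Sigma(0)$ the one-forms $H^\flat$ and $h^\flat$ are closed, and $|H|^2=|h|^2=2q$. The integral curves of both fields therefore solve Newton's equation on $\Sigma(0)$ with force $\nabla_\Sigma q$. If $H=\pm h$ at one point, then this holds along the entire field line through that point. That line is dense, which contradicts (2.6). So $H$ and $h$ are nowhere collinear, and
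$$\|z(0)\|_{H^{1/2}}\lesssim\|\partial_\parallel z(0)\|_{H^{-1/2}}+\|\operatorname{div}(\zeta h')\|_{H^{-1/2}}+\|z(0)\| .$$
The second term on the right is bounded by $C\|\nabla_x\Phi_\zeta\|$. For the first, the identity $\partial_r(k_\parallel z_k)=k_\parallel P_{3,k}-k_\perp P_{2,k}$ and $z_k(\ell)=0$ give
$$|k_\parallel z_k|^2\big|_{r=0}\lesssim|k|\,\|P_k\|^2 .$$

In both cases, $\|U\|_{\mathbb V}^2$ is bounded by $C\mathcal W_+$ plus a negligible quantity. Together with Step 1, this proves the proposition. ∎

### 3.4 Existence and tangential estimates

**Lemma 3.4.** *Let $\mathbb V\subset\mathbb H$ be any separable Hilbert spaces, densely and continuously embedded, on which translations in $\theta$ act continuously by isometries. Consider*
$$g(t;U_{tt},\tilde U)+g_1(t;U_t,\tilde U)+g_0(t;U,\tilde U)+\mathfrak a(t;U,\tilde U)=\langle\mathsf f(t),\tilde U\rangle\qquad(\tilde U\in\mathbb V).\tag{3.10}$$
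*Assume that:*

- *the forms $g,g_1,g_0$ are bounded on $\mathbb H$, and $g$ is symmetric and coercive;*
- *the form $\mathfrak a$ is bounded and symmetric on $\mathbb V$, and satisfies the inequality of Proposition 3.3;*
- *the derivatives of order at most $s$ of these forms in $(t,\theta)$ have norms at most $A_s=C_s(1+|W|_{s+d})$;*
- *$\mathsf f$ vanishes in the past and is tamely bounded in $L^\infty_t\mathbb V'$.*

*Then (3.10) has a unique solution in $C^\infty_t\mathbb V$ vanishing in the past. It is tamely bounded in $L^\infty_t\mathbb V$, with constants depending only on those in the assumptions.*

*Proof.* We use Galerkin spaces spanned by finitely many elements with a single Fourier frequency, together with their translates. These spaces are invariant under $\nabla_\theta$. Let $\partial^\beta$ denote derivatives in $(t,\theta)$, and put
$$\mathcal E_s=\sup_t\sum_{|\beta|\le s}\big(\|\partial_t\partial^\beta U\|_{\mathbb H}+\|\partial^\beta U\|_{\mathbb V}\big).$$
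Apply $\partial^\beta$ to the equation and test with $\partial_t\partial^\beta U$. Integrate by parts in time in the source term and in the commutators with $\mathfrak a$. Terms with at most one derivative on a form are handled by Gronwall's inequality. We obtain
$$\mathcal E_s\le C_s\Big(\sup_t\sum_{|\beta|\le s+1}\|\partial^\beta\mathsf f\|_{\mathbb V'}+\sum_{i=2}^{s+1}A_i\,\mathcal E_{s+1-i}\Big).$$
Interpolation gives
$$|W|_{d+i}|f|_{d+l}\lesssim|W|_{d+i+l}|f|_d+|W|_d|f|_{d+i+l},$$
and the same inequality with $W$ in place of $f$. After increasing $d$ by one, the tame bound follows by induction on $s$. Weak limits give a solution, and the estimate with $s=0$ gives uniqueness. ∎

By Lemma 3.1, the weak form of $\mathbb L(X)Y=f$ is (3.10), with $\mathfrak a$ the polarization of $\mathcal W$ and $g(U,\tilde U)=\int\rho_0\,\mathsf MU\cdot\mathsf M\tilde U$. We check the remaining assumptions.

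All terms other than the vacuum term are built from coefficients $\mathrm c$ and the quantities in the norm of $\mathbb V$. Their derivatives therefore have the required bounds.

For the vacuum term, map $(-1,0)\times\mathbb T^2$ onto $\Omega^-(t)$ by $\Theta(t,0,\cdot)^{-1}$ horizontally and by an affine map vertically. The term becomes $\langle\mathsf R\tilde z(0),\mathsf A^{-1}\mathsf Rz(0)\rangle$. Here $\mathsf R:H^{1/2}\to H^{-1/2}$ is a first-order differential operator, and $\mathsf A$ is a coercive Dirichlet form on a fixed subspace of $H^1$. The required bounds follow from $\partial\mathsf A^{-1}=-\mathsf A^{-1}(\partial\mathsf A)\mathsf A^{-1}$ and interpolation.

Finally, in the coordinates $\theta$,
$$\Lambda f_\Theta\,dx'=(r^\alpha f_*+g_*\omega^\perp)\,d\theta,\qquad\int g_*\,d\theta=0,\tag{3.11}$$
with $f_*$ and $g_*$ tamely bounded. Since $\tilde\chi=\kappa\tilde z-\tilde\psi$, estimate (3.9) shows that the source is tamely bounded in $\mathbb V'$.

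Lemma 3.4 now gives a unique weak solution. By (3.9),
$$\zeta,\ \zeta_r,\ \nabla\chi,\ r^{\alpha/2}\vartheta\quad\text{are tamely bounded in }L^\infty_tL^2_{r,x'}.\tag{3.12}$$
This regularity allows us to reverse the integrations by parts in Lemma 3.1, because those in $r$ involved only products $z\tilde z$.

### 3.5 The problem on a flux surface

To obtain regularity in $r$, we introduce $\pi=\delta q$. Its definition and the vertical equation give
$$
\begin{aligned}
(\gamma p+|H|^2)\,\zeta_r&=H\cdot\delta(\Gamma B)+\gamma pJ\,\delta n/n-J\pi,\\
\pi_r&=f_Z+\delta(B\cdot\nabla H_1)-\delta(ma_1).
\end{aligned}\tag{3.13}
$$
We use the first line to eliminate $\zeta_r$ wherever else it occurs. The right sides of (3.13) are then tangential differential expressions in $\zeta,\pi,\nabla\chi,r^\alpha\vartheta$ with coefficients in $\mathcal C^1$, apart from $f_Z$. The second component of $\mathbb L(X)Y=f$ becomes
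$$\mathcal A(r)\vartheta=f_\Theta-\mathcal B(r)(\zeta,\pi).\tag{3.14}$$
The operators $\mathcal A(r)$ and $\mathcal B(r)$ act only in $(t,x')$. By (3.1), their coefficients are in $\mathcal C^1$ up to $r=0$.

**Lemma 3.5.** *Let $i\in\{0,1\}$, and let $\mathsf g\in\mathcal C^i$ vanish in the past. Then $\mathcal A(r)\vartheta=\mathsf g$ has a unique solution in $\mathcal C^i$ vanishing in the past, and*
$$|\vartheta|_{i,s}\le C_s\big(|\mathsf g|_{i,s+d}+|W|_{s+d}|\mathsf g|_{i,d}\big).$$
*If $\mathsf g$, the coefficients, and all their tangential derivatives are $C^l$ in $y=r^{1/L}$, then the same is true of $\vartheta$.*

*Proof.* Fix $r>0$. The quadratic form of $\Lambda\mathcal A(r)$ is obtained from the second variation by setting $\zeta=0$ and treating $\delta J$ as an independent variable determined by $\pi=0$. The equation $\pi=0$ says that $\delta J$ minimizes the form.

Put $\varsigma=\partial_\perp\chi-\delta J/J$ and $B_*=\Delta(\nabla\Theta)^{-1}\omega^\perp$. Since $\delta B=B\partial_\perp\chi-B_*\partial_\parallel\chi$, the squares in (3.5) and (3.6) are
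$$J^{-1}|\varsigma\,\Gamma B-(\partial_\parallel\chi)\Gamma B_*|^2+\gamma pJ(\varsigma+\partial_\parallel\sigma+\mathrm c\vartheta)^2 .$$
The vectors $\Gamma B$ and $\Gamma B_*$ are independent. Minimizing in $\varsigma$ and including the second term of (3.7), we find the potential part
$$\int\Big(\mathrm c_1(\partial_\parallel\chi)^2+r^{\alpha+1}\mathrm c_2(\partial_\parallel\sigma+\mathrm c\,\partial_\parallel\chi+\mathrm c\vartheta)^2+r^\alpha(\mathrm c\,\sigma\partial_\parallel\chi+\vartheta\cdot\mathrm c\vartheta)\Big)d\theta,\tag{3.15}$$
where $\mathrm c_1,\mathrm c_2$ have positive lower bounds. The kinetic part is $-\int\rho_0|\partial_t(\Gamma u)|^2d\theta$.

Apply Lemma 3.4 on $\mathbb T^2$ with the squared norms
$$r^\alpha\|\vartheta\|^2\quad\text{and}\quad r^\alpha\|\vartheta\|^2+\|\partial_\parallel\chi\|^2+r^{\alpha+1}\|\partial_\parallel\sigma\|^2 .$$
Its assumptions hold uniformly in $r$, by (3.8) and (3.11). We obtain a unique solution. By (3.8), the zero-mean part $\chi^\circ=\chi-\int\chi\,d\theta$ is tamely bounded uniformly in $r$.

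Next, test the equation only with $\tilde\vartheta$ for which $\tilde\chi$ is independent of $\theta$. The first term of (3.15) and the source term $g_*$ drop out, and we can divide by $r^\alpha$. The result is a problem (3.10) for $\vartheta-\chi^\circ\omega^\perp$ on this subspace, with squared norms
$$\|\vartheta\|^2\quad\text{and}\quad\|\vartheta\|^2+r\|\partial_\parallel\sigma\|^2 .$$
Its source consists of $f_*$ and derivatives of $\chi^\circ$. A second application of Lemma 3.4 and Sobolev's inequality show that $\mathcal A(r)^{-1}$ satisfies tame estimates uniformly for $r\in(0,\ell]$.

The identity
$$\vartheta(r)-\vartheta(r')=\mathcal A(r)^{-1}\big[\mathsf g(r)-\mathsf g(r')-(\mathcal A(r)-\mathcal A(r'))\vartheta(r')\big]$$
shows that $\vartheta$ and its tangential derivatives are uniformly continuous in $r$. They therefore extend to $r=0$. If $\mathsf g\in\mathcal C^1$, the identity also gives $\vartheta_r=\mathcal A^{-1}(\mathsf g_r-\mathcal A_r\vartheta)$, to which the case $i=0$ applies. Repeating this argument in the variable $y$ proves the last assertion. ∎

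### 3.6 Proof of Theorem 3.1

By (3.12) and the first line of (3.13), $\pi$ is tamely bounded in $L^2$. The second line holds in distributions and gives the same bound for $\pi_r$. Hence $\zeta$ and $\pi$ are tamely bounded in $\mathcal C^0$.

Equation (3.14) holds for almost every $r$. The uniqueness for fixed $r>0$ in the proof of Lemma 3.5 identifies $\vartheta$ with the solution constructed there, so $\vartheta\in\mathcal C^0$. We then obtain in turn:

- $\zeta,\pi\in\mathcal C^1$, from (3.13);
- $\vartheta\in\mathcal C^1$, from Lemma 3.5;
- $\zeta\in\mathcal C^2$, from the first line of (3.13).

Each step loses a fixed number of tangential derivatives, which proves (3.3). The weak formulation now gives the boundary equation at $r=0$. Uniqueness follows from Lemma 3.4. ∎

## 4 Nonlinear Analysis

### 4.1 Approximate solutions

By compatibility and Borel's lemma, there is a pair $X^a$ with Taylor coefficients $X_i$ at $t=0$. Adding the flat function $1-Z^a|_{r=\ell}$ to $Z^a$ makes it a state for small times. The Taylor coefficients of $\mathbb P(X^a)$ vanish for $r>0$, and by continuity also at $r=0$. Thus $\mathbb P(X^a)$ vanishes in the past.

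If $\alpha$ is rational and the data are smooth, the recursion expresses each $X_i$ as a smooth function divided by a power of $y$. Being continuous, $X_i$ is smooth. In this case we choose $X^a$ smooth.

### 4.2 Nash–Moser iteration

Write $\mathcal G(W)=\mathbb P(X^a+W)$. For large $d$, small $T_0$, and $W,Y$ vanishing in the past with $|W|_d,|W+Y|_d\le1$, we have
$$
\begin{gathered}
|\mathcal G(W)|_s\le C_s(1+|W|_{s+d}),\qquad|\mathcal G'(W)Y|_0\le C|Y|_d,\\
|\mathcal G(W+Y)-\mathcal G(W)-\mathcal G'(W)Y|_0\le C|Y|_d^2 .
\end{gathered}\tag{4.1}
$$
Starting from $W_0=0$ and $R_0\ge2$, define
$$Y_i=\mathbb L(X^a+W_i)^{-1}\mathcal G(W_i),\qquad W_{i+1}=W_i-S_{R_i}Y_i,\qquad R_{i+1}=R_i^{3/2}.$$

**Lemma 4.1.** *If $R_0$ is large and then $T$ is small, we have for all $i$*
$$|W_i|_{2d}\le1,\qquad|\mathcal G(W_i)|_0\le R_i^{-25d}.\tag{4.2}$$
*Moreover, $|Y_i|_s\le C_sR_i^{-19d}$ for all $s$.*

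*Proof.* All constants below are independent of $i$, $R_0$ and $T$. Suppose (4.2) holds up to the index $i$. By (3.3) and (4.1),
$$1+|W_{l+1}|_s\le C_sR_l^{2d}(1+|W_l|_s)\qquad(l\le i,\ s\ge2d).$$
Since $\prod_{l<i}R_l\le R_i^2$ and $R_i$ grows faster than exponentially,
$$|W_i|_s+|\mathcal G(W_i)|_s\le C_sR_i^{5d}\qquad\text{for every }s .$$
Interpolating between (4.2) and a sufficiently high norm gives $|\mathcal G(W_i)|_s\le C_sR_i^{-24d}$. Then (3.3) gives $|Y_i|_s\le C_sR_i^{-19d}$. Summing these bounds, we get $|W_{i+1}|_{2d}\le1$ for large $R_0$.

By (3.2) and (4.1),
$$|\mathcal G(W_{i+1})|_0\le C\big(|(1-S_{R_i})Y_i|_d+|\mathcal G(W_i)|_1|Y_i|_1+|Y_i|_d^2\big)\le CR_i^{-38d}.$$
For large $R_0$ this is at most $R_{i+1}^{-25d}$. Having fixed $R_0$, we choose $T$ so small that $|\mathbb P(X^a)|_0\le R_0^{-25d}$. This starts the induction. ∎

### 4.3 Proof of Theorem 2.1

**Existence.** By Lemma 4.1, $W_i$ converges in every norm $|\cdot|_s$ to some $W$ vanishing in the past, and $X=X^a+W$ solves (2.3). We decrease $T$ so that (2.6) holds at every time in $[0,T]$.

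**Uniqueness.** Let $\tilde X$ be another solution, and suppose that $t_0<T$ is the last time up to which $\tilde X=X$. The difference $Y=\tilde X-X$ is flat at $t_0$. For $t_0=0$ this holds because the data determine all Taylor coefficients. Apply Theorem 3.1 from time $t_0$, with $X^a=X$ and $W=0$. Since $\mathbb L(X)=\mathbb P'(X)$, Taylor's formula and interpolation give, on $[t_0,t_0+t]$,
$$|Y|_0\le C|\mathbb P'(X)Y|_d\le C|Y|_{2d}^2\le C|Y|_0|Y|_{4d}.$$
As $t\to0$ we have $|Y|_{4d}\to0$. Hence $Y=0$ slightly beyond $t_0$, a contradiction.

**Smoothness.** Solve $q=n^\gamma J^{-\gamma}+|\Gamma B|^2/(2J^2)$ for $J$. The equations $Z_r=J$ and $E_Z=0$ then express $\partial_y(Z,q)$ smoothly in terms of $y$ and tangential derivatives of $(Z,q,\Theta)$. The equation $\Lambda^{-1}E_\Theta=0$ now contains no $r$-derivative, and its linearization in $\Theta$ is $\mathcal A(r)$.

Suppose that $(Z,q,\Theta)$ and its tangential derivatives are $C^l$ in $y$. This is true for $l=1$. Then $(Z,q)$ is $C^{l+1}$. Differentiating $\Lambda^{-1}E_\Theta=0$ shows that $\mathcal A\,\partial_y(\Theta-\Theta^a)$ is $C^l$. Since $\partial_y(\Theta-\Theta^a)$ vanishes in the past, Lemma 3.5 shows that $\Theta$ is $C^{l+1}$. Induction completes the proof. ∎

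## 5 Necessity of the Diophantine Condition

We now prove Theorem 2.2. In the recursion for $X_i$ at a planar equilibrium, the coefficients and their derivatives grow at most like powers of $1/r$. Hence, for $f\in\mathscr F$, every $X_i$ with $i\ge1$ is flat at $r=0$ and $r=\ell$, and the data are compatible. Assertion (1) follows from Theorem 2.1.

For (2), assume that (2.4) fails. We will show that a resonant mode must have essentially zero pressure and zero displacement at the interface, and that a wave arriving from the interior cannot meet both conditions.

### 5.1 Reduction to small data

Choose $\delta_0,\delta_1>0$ with $(1-\delta_0)(1+1/\alpha)=1+\delta_1$. Let $M$ be a large integer, to be fixed in §5.2 in terms of $\alpha$ and $\delta_0$.

Let $\mathscr F_i$ be the set of $f\in\mathscr F$ for which (2.3) has a solution on $[0,1/i]$, possibly of finite regularity, such that:

- $J$, $\Delta$ and $1+\varphi$ are at least $1/i$;
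- $Z,Z_r,Z_{rr},\Theta-x',\Theta_r$ have $W^{M,\infty}$ norms at most $i$ in the variables $(t,y,x')$.

These sets are closed by the Arzelà–Ascoli theorem. Their union contains every $f$ that admits a smooth solution. By Baire's theorem, it suffices to show that each $\mathscr F_i$ has empty interior.

Suppose otherwise. Functions supported in $0<r<\ell$ are dense in $\mathscr F$. So there are $r_0>0$, an integer $M'$, and $f_0$ vanishing for $r\le3r_0$, such that $f_0+f_1\in\mathscr F_i$ for all $f_1\in\mathscr F$ that are small in $C^{M'}$.

Fix $N_1>\max\{3M',(3\alpha+8)/\delta_1\}$. Since (2.4) fails, there are arbitrarily large $k\in2\pi\mathbb Z^2$ with
$$|k_\parallel(0)|\le\varepsilon:=|k|^{-N_1}.$$
For such $k$ take
$$f_1=\varepsilon\,\phi(r/r_1)\cos(k\cdot x'),\qquad r_1=|k|^{-3},$$
where $\phi\in C_c^\infty(1,2)$ is nonnegative and not identically zero. Then $f_0+f_1\in\mathscr F_i$ for large $k$. All constants below are independent of $k$.

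On $r_0<r<3r_0$ the data are those of the equilibrium, and (1.1) is uniformly symmetric hyperbolic. By finite propagation speed, the solution equals $\bar X$ near $r=2r_0$ on a fixed interval $[0,t_0]$. We replace it by $\bar X$ for $r\ge2r_0$. This gives a uniformly bounded solution $X=\bar X+(\zeta,\vartheta)$ with $X_1=(f_1,0)$.

### 5.2 Size of the perturbation

Since $\boldsymbol j_{\rm c}$ is constant, the energy
$$\int\frac m2|v|^2+\Big[\int\Big(\mathfrak e(n,J)+\frac{|\Gamma B|^2}{2J}\Big)+\mathfrak s\int|N|\,dx'-\frac12\int_{\Omega^-(t)}|h|^2\Big]$$
is conserved. We claim that the bracket is smallest at $\bar X$.

The first integrand in the bracket is convex in $(n,J,\Gamma B)$, and the means of $n$ and $B$ on each surface are fixed. Its integral therefore exceeds the equilibrium value by at least $\bar q\int(\varphi-\bar\varphi)$. By Dirichlet's principle, $\frac12\int|h|^2$ exceeds its equilibrium value by at most the same amount. Since also $|N|\ge1$, the claim follows.

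Thus $\int m|v|^2\lesssim\varepsilon^2$, and integration in time gives $\|r^{\alpha/2}(\zeta,\vartheta)\|\lesssim\varepsilon$.

For some integer $l$ depending on $\alpha$, the function $y^l(\zeta,\vartheta)$ is therefore $O(\varepsilon)$ in $L^2(dt\,dy\,dx')$ and bounded in $W^{M,\infty}$. We interpolate and then divide by powers of $y$, which costs a fixed number of derivatives by Taylor's formula. If $M$ is large,
$$|\zeta|_{1,d}+|\vartheta|_{0,d}\lesssim\varepsilon_1:=\varepsilon^{1-\delta_0}.\tag{5.1}$$
Here $d$ is fixed large enough for the quadratic remainders below.

### 5.3 The resonant mode

In this section $\partial_\parallel$ and $\partial_\perp$ act on $x'$. Put $\bar p=p_0\bar J^{-\gamma}$ and
$$\pi=q-\bar q,\qquad \varsigma=\partial_\perp\chi-\zeta_r/\bar J,\qquad p_*=\gamma\bar p(\partial_\parallel\sigma+\varsigma).$$
Expanding (2.3) at $\bar X$, we obtain the following equations with errors $O(\varepsilon_1^2)$, uniformly in $r$:
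$$
\begin{aligned}
\pi_r&=\bar J^{-1}\partial_\parallel^2\zeta-\rho_0\zeta_{tt},&\qquad \bar J\partial_\perp\pi&=\rho_0\chi_{tt}-\bar J^{-1}\partial_\parallel^2\chi,\\
\sigma_{tt}&=\bar J\rho_0^{-1}\partial_\parallel p_*,&\pi&=p_*+\bar J^{-2}\varsigma .
\end{aligned}\tag{5.2}
$$
The equation for $\sigma$ has been divided by $\rho_0$. Its error remains uniform because $\omega\cdot E_\Theta$ contains the factor $r^\alpha$.

Let a hat denote integration against $e^{-|k|t-ik\cdot x'}$ over $[0,t_0]\times\mathbb T^2$. Contributions from $t=t_0$ are exponentially small in $|k|$. Set
$$A=\rho_0|k|^2+k_\parallel^2/\bar J .$$
The last two equations of (5.2) give $\hat\varsigma=g\hat\pi+O(\varepsilon_1^2)$, where
$$g^{-1}=\bar J^{-2}+\gamma\bar p\Big(1+\frac{\gamma\bar p\bar Jk_\parallel^2}{\rho_0|k|^2}\Big)^{-1}\asymp1 .$$
Since $\hat\chi=O(\varepsilon_1)$, the second equation gives
$$(A+\varepsilon_1)\hat\chi=i\bar Jk_\perp\hat\pi+O(\varepsilon_1^2).\tag{5.3}$$
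Using $\hat\zeta_r=\bar J(ik_\perp\hat\chi-\hat\varsigma)$, we arrive at
$$\hat\pi_r=-A\hat\zeta+\tfrac12\varepsilon\rho_0\phi(r/r_1)+e_1,\qquad\hat\zeta_r=-G\hat\pi+e_2,\qquad G=\frac{\bar J^2k_\perp^2}{A+\varepsilon_1}+\bar Jg .\tag{5.4}$$
Because $\int_I(r^\alpha+\varepsilon_1)^{-1}dr\lesssim\varepsilon_1^{1/\alpha-1}$,
$$\|e_1\|_{L^\infty}\lesssim\varepsilon_1^2,\qquad\|e_2\|_{L^1}\lesssim|k|\varepsilon_1^{1+1/\alpha},\qquad\|G\|_{L^1}\lesssim|k|^2\varepsilon_1^{1/\alpha-1}.\tag{5.5}$$

At $r=0$ we have $A\lesssim\varepsilon_1$, so (5.3) gives $\hat\pi(0)=O(\varepsilon_1^2)$. The equation $E_\Sigma=0$ gives
$$\hat\pi(0)+\Big(\mathfrak s|k|^2+\frac{(\bar h'\cdot k)^2}{|k|}\tanh\big(|k|(1+\bar\varphi)\big)\Big)\hat\zeta(0)=O(\varepsilon_1^2).$$
The vector $k$ is almost perpendicular to $\omega(0)$, so by (2.6) the factor multiplying $\hat\zeta(0)$ is bounded below. Hence
$$|\hat\pi(0)|+|\hat\zeta(0)|\lesssim\varepsilon_1^2,\qquad\hat\zeta(\ell)=0 .\tag{5.6}$$

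### 5.4 Proof of Theorem 2.2

Consider the homogeneous system
$$\pi^*_r=-A\zeta^*,\qquad\zeta_r^*=-G\pi^*,\qquad\zeta^*(\ell)=0,\quad\pi^*(\ell)>0 .$$
Since $A\ge0$ and $G>0$, both components are nonnegative and nonincreasing. We normalize them by $\pi^*(0)=1$. Then $\pi^*\le1$ and $\zeta^*(r)\le\int_r^\ell G$.

Integrate $(\hat\pi\zeta^*-\hat\zeta\pi^*)_r$ over $I$. By (5.4)–(5.6),
$$\varepsilon\int_I\rho_0\,\phi(r/r_1)\,\zeta^*\,dr\lesssim|k|^2\varepsilon_1^{1+1/\alpha}=|k|^2\varepsilon^{1+\delta_1}.\tag{5.7}$$

It remains to bound $\zeta^*$ from below. By (2.5) and $k_\parallel(0)^2\le\varepsilon_1$,
$$A+\varepsilon_1\asymp|k|^2(r^\alpha+r^2)+\varepsilon_1 .$$
Hence $A(r)G(r')\lesssim|k|^2$ for $r\le r'$, which gives $A\zeta^*\lesssim|k|^2$. It follows that $\pi^*\ge\frac12$ on $[0,3r_1]$ for large $k$. Since $G\gtrsim1$, we obtain $\zeta^*\gtrsim r_1$ on $[r_1,2r_1]$.

The left side of (5.7) is therefore at least a constant times $\varepsilon r_1^{\alpha+2}$. This yields
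$$1\lesssim|k|^{3\alpha+8-N_1\delta_1},$$
which is false for large $k$ by the choice of $N_1$. Every $\mathscr F_i$ thus has empty interior, and Theorem 2.2 is proved. ∎
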